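# Periodic orbits determine a Sinai billiard

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a planar Sinai billiard is determined up to isometry by the marked lengths of its non-grazing periodic orbits. This answers a question of Finamore and Leguil, whose rigidity theorem also requires the lengths of curves that glide along the scatterers. With their marking, by homotopy classes, our result holds for $C^2$ scatterers, finite or infinite horizon, and an unknown flat torus. For finite horizon we also prove it when an orbit is marked only by the sequence of scatterers it visits.

## 1. Introduction

Let $\Lambda\subset\mathbb R^2$ be a lattice. Take a nonempty $\Lambda$-invariant family of pairwise disjoint compact convex sets, the *scatterers*. Assume that there are finitely many modulo $\Lambda$, and that each is bounded by a $C^2$ curve of positive curvature. Let $\Omega$ be the complement of their interiors. We call $Q=\Omega/\Lambda$ a *Sinai table*. It has *finite horizon* if every line meets the interior of a scatterer. Two tables are *isometric* if an isometry of the flat tori carries one onto the other.

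A billiard trajectory is *regular* if it has infinitely many collisions in both time directions and none is grazing. "Periodic" means periodic in $Q$.

Let $S$ be the double of $Q$ along its boundary, a closed orientable surface of genus at least two, and let $G=\pi_1(S)$. For $\gamma\in G$, let $\ell(\gamma)$ be the least length in its free homotopy class. A regular periodic orbit lifts to $S$ by changing copy at every collision, and the lift closes after an even number of collisions. We call $\gamma$ a *billiard class* if such a closed curve represents it. In that case $\ell(\gamma)$ is the length of the curve.

### Previous results

Otal [Ot] and Croke [Cr] proved marked length spectrum rigidity for negatively curved surfaces.

For open dispersing billiards, the marked length spectrum determines the Lyapunov exponents of periodic orbits [BDKL]. It determines analytic tables under symmetry and genericity assumptions [DKL]. For three analytic scatterers, it determines the third from the other two [Os].

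For Sinai tables the best result is due to Finamore and Leguil [FL]. They call the function $\ell$ on all of $G$ the *enriched* marked length spectrum. They prove that two finite-horizon tables with $C^3$ scatterers and the same enriched spectrum are isometric. Their data always include curves that glide along the boundary, which are not billiard orbits. They ask whether the periodic billiard orbits suffice, that is, "whether the billiard marked length spectrum encodes the enriched spectrum".

### New results

Primes refer to a second table.

**Theorem A.** *Let $Q,Q'$ be Sinai tables, of finite or infinite horizon, and let $\psi:G\to G'$ be an isomorphism. Suppose that $\ell'(\psi\gamma)=\ell(\gamma)$ for every billiard class $\gamma$ of $Q$. Then $\ell'\circ\psi=\ell$ on all of $G$, and $Q,Q'$ are isometric.*

This answers the question affirmatively. We do not even assume that $\psi\gamma$ is a billiard class of $Q'$.

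The usual marking in billiard theory carries no homotopy information about the flights. The *itinerary* of a regular trajectory in $\Omega$ is the sequence of scatterers it hits.

**Theorem B.** *Let $Q,Q'$ have finite horizon. Let $O\mapsto O'$ be a bijection between their scatterers and $A:\Lambda\to\Lambda'$ an isomorphism, with $(O+\mathbf e)'=O'+A\mathbf e$ for $\mathbf e\in\Lambda$. Suppose that this bijection identifies the two sets of itineraries of regular periodic orbits, and that corresponding orbits have equal lengths. Then $Q,Q'$ are isometric.*

We do not address the further question in [FL] of whether itineraries without lengths suffice.

### Method

The continuation in Section 6 draws on Stoyanov's proof of lens rigidity for obstacles [St]. There, equal travelling times give a symplectic correspondence of rays that matches tangencies. Agreement of the obstacles is then continued along paths of rays, which cross tangencies one at a time and avoid a small exceptional set.

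Here no ray escapes, so the correspondence must be built from periodic orbits. Sections 3 and 4 do this: billiard classes contain semigroups whose limit sets carry almost all trajectories, and lengths on a semigroup determine the Liouville measure on its limit set. Section 5 obtains the isometry from Otal's averaging argument and a continuation along trajectories. Section 6 shows that lengths detect single tangencies, and then continues the correspondence around the multiple ones.

The CAT(0) double and its Liouville current are used in [FL], following [Bo, Ot]. We do not use the rigidity theorems of [FL] or [St].

Throughout, $c,C>0$ are constants depending only on the tables, and $\tau_*>0$ is the least distance between scatterers.

## 2. The double and its Liouville current

Let $X$ be the universal cover of $S$, with its length metric $d$. A *wall* is a component of the preimage of $\partial Q$. A *regular line* is a lift of a regular trajectory that crosses a wall at every collision. We use four basic facts.

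**(G1)** *$X$ is a proper CAT(0) space. Walls and regular lines are geodesics.*

Planar Jordan domains are CAT(0) in their intrinsic metric [Bi]. Boundary arcs of $Q$ are locally minimizing, because projection onto a convex scatterer is 1-Lipschitz. Now apply the gluing and Cartan–Hadamard theorems [BH, II.11.1, II.4.1]. Regular lines are local geodesics because a reflection point minimizes $|p-y|+|y-q|$ over the scatterer.

A geodesic segment consists of finitely many straight segments and wall arcs. At a transversal wall crossing it obeys the reflection law. Angles at walls are the Euclidean angles after unfolding. Hence a complete geodesic that meets a regular line either equals it or crosses it exactly once, at a nonzero angle.

**(G2)** *A geodesic segment that crosses a wall transversally at an interior point lies in no isometrically embedded two-dimensional convex Euclidean set.*

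Otherwise nearby parallel segments would be parallel to it both before and after reflection. This is impossible, since the normals at nearby boundary points differ.

By the flat strip theorem [BH, II.2.13], a regular line is therefore the only geodesic with its endpoints at infinity. Also, the wall points are exactly the points with no Euclidean neighbourhood.

**(G3)** *$X$ is Gromov hyperbolic, and $\bar X=X\cup\partial X$ is a closed disc.*

This follows by comparison with a hyperbolic metric on $S$. A regular line crosses a complete geodesic if and only if their endpoints are linked. By (G2) and Arzelà–Ascoli, regular lines depend continuously on their endpoints. So do the intersection point and the angle of two crossing regular lines.

**(G4)** *There is a $G$-invariant measure $\lambda$ on oriented regular lines with the following property. On the lines crossing a geodesic from right to left, at arclength $t$ and angle $\theta\in(0,\pi)$, it equals $\sin\theta\,dt\,d\theta$.*

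This is the flux of the invariant Liouville measure, for which almost every trajectory is regular (see [CM, Ch. 2]). It gives Crofton's formula
$$\lambda\{\text{lines separating }p\text{ from }q\}=4d(p,q).\tag{1}$$

We regard $\lambda$ as a measure on the space $\partial^2X$ of ordered pairs of distinct boundary points. Every regular line lies in its support. The lines meeting a compact set have finite measure. The lines through a given point of $\bar X$ form a null set. For a boundary point this follows from Fubini's theorem, since each point of a wall is joined to it by only one ray.

Fix $o\in X$. For $p\in\bar X$, let $\chi_p$ be the indicator of the set of lines separating $o$ from $p$, and put
$$(p|q)=\tfrac14\int\chi_p\chi_q\,d\lambda .$$
By (1), this is the Gromov product at $o$ when $p,q\in X$. Define
$$\operatorname{cr}(\xi_1,\xi_2;\zeta_1,\zeta_2)=(\xi_1|\zeta_1)+(\xi_2|\zeta_2)-(\xi_1|\zeta_2)-(\xi_2|\zeta_1).$$

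**Lemma 1.** *The function $(p|q)$ is finite and continuous on $\bar X\times\bar X$ minus the diagonal of $\partial X$. For disjoint closed arcs $[\xi_1,\xi_2]$ and $[\zeta_1,\zeta_2]$ of $\partial X$,*
$$\lambda([\xi_1,\xi_2]\times[\zeta_1,\zeta_2])=2\,|\operatorname{cr}(\xi_1,\xi_2;\zeta_1,\zeta_2)|.$$

*Proof.* A line separating $o$ from both $p$ and $q$ contains points $p_1\in[o,p]$ and $q_1\in[o,q]$. By hyperbolicity it passes within $(p_1|q_1)+C$ of $o$. This bound is locally uniform on the stated set of pairs. Since $\chi_{p_n}\to\chi_p$ almost everywhere when $p_n\to p$, dominated convergence gives continuity.

Next,
$$\operatorname{cr}=\tfrac14\int(\chi_{\xi_1}-\chi_{\xi_2})(\chi_{\zeta_1}-\chi_{\zeta_2})\,d\lambda .$$
The integrand is nonzero exactly on the lines with one endpoint in each arc. There it is $\pm1$, with a sign fixed by the cyclic order of the four points. Counting both orientations gives the formula. ∎

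In Sections 3–5 we identify $G$ with $G'$ by $\psi$, and $\partial X$ with $\partial X'$ by the induced equivariant homeomorphism.

## 3. Lengths on a semigroup

Write $\gamma^-,\gamma^+$ for the repelling and attracting fixed points of $\gamma\ne1$. For a semigroup $H\subset G\setminus\{1\}$, let $H^\pm$ be the closure of $\{\gamma^\pm:\gamma\in H\}$. Put $E_H=(H^-\times H^+)\cap\partial^2X$.

**Lemma 2.** *The pairs $(\gamma^-,\gamma^+)$ with $\gamma\in H$ are dense in $E_H$. If $\ell=\ell'$ on $H$, then $\lambda$ and $\lambda'$ have the same restriction to $E_H$.*

*Proof.* Let $\gamma,\eta\in H$. Then $\gamma^-\ne\eta^+$. Otherwise they would lie in one cyclic subgroup, and $\gamma^i\eta^j=1$ for some $i,j>0$. Likewise $\eta^-\neq\gamma^+$. For $\sigma_n=\gamma^n\eta^n$, north–south dynamics gives
$$\sigma_n^+\to\gamma^+,\qquad \sigma_n^-\to\eta^-,\qquad \eta^n\sigma_n^+\to\eta^+ .$$
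This proves the density statement.

Let $B_\xi(p,q)=\lim_{x\to\xi}\big(d(p,x)-d(q,x)\big)$ be the Busemann cocycle. We have $B_\xi(p,o)=d(p,o)-2(p|\xi)$ and $\ell(\gamma)=B_{\gamma^+}(\gamma^{-1}o,o)$. The cocycle identity gives
$$\ell(\sigma_n)=B_{\eta^n\sigma_n^+}(\gamma^{-n}o,o)+B_{\sigma_n^+}(\eta^{-n}o,o).$$
Subtract the corresponding expressions for $\ell(\gamma^n)$ and $\ell(\eta^n)$. By Lemma 1,
$$\ell(\gamma^n\eta^n)-n\ell(\gamma)-n\ell(\eta)\longrightarrow 2\operatorname{cr}(\gamma^-,\eta^-;\gamma^+,\eta^+).$$
The same holds in $X'$.

Fix disjoint closed arcs $I,J$. By density and Lemma 1, the finite signed measure $\lambda-\lambda'$ on $I\times J$ vanishes on every box $[\xi_1,\xi_2]\times[\zeta_1,\zeta_2]$ with $\xi_i\in H^-\cap I$ and $\zeta_i\in H^+\cap J$. The sides of such boxes are null for both measures.

The set $H^-\cap[\xi_1,\xi_2]$ is obtained from $[\xi_1,\xi_2]$ by removing countably many disjoint open arcs with endpoints in $H^-$. The same is true for $H^+$. Removing these arcs in each variable in turn shows that $\lambda-\lambda'$ vanishes on
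$$(H^-\cap[\xi_1,\xi_2])\times(H^+\cap[\zeta_1,\zeta_2]).$$
These sets form a $\pi$-system generating the Borel sets of $E_H\cap(I\times J)$. Countably many products $I\times J$ cover $\partial^2X$. ∎

## 4. Semigroups of periodic orbits

### 4.1. A convexity estimate

Let $(O_i)$ be scatterers with $O_i\ne O_{i+1}$. Given $y_i\in O_i$, let $u_i$ be the unit vector from $y_i$ to $y_{i+1}$. Call $(y_i)$ a *chain* if
$$\langle y_i-x,\;u_i-u_{i-1}\rangle\ge0\qquad\text{for all }i\text{ and all }x\in O_i .\tag{2}$$

If $u_i\neq u_{i-1}$, then (2) says that $y_i\in\partial O_i$ and that the path reflects transversally there. In that case $|u_i-u_{i-1}|=2\cos\varphi_i$, where $\varphi_i$ is the angle with the normal. Billiard trajectories are chains, but a general chain may pass through scatterers.

Suppose $O_{i+N}=O_i+\mathbf e$. Among sequences with $y_{i+N}=y_i+\mathbf e$, the length of one period is a convex function on a compact convex set. Its minimizers exist, and they are exactly the periodic chains.

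Let $(x_i),(y_i)$ be chains with directions $v_i,u_i$, whose scatterers agree for $m\le i\le n$. Put
$$r_i=x_i-y_i,\quad w_i=v_i-u_i,\quad a_i=|v_i-v_{i-1}|,$$
$$q_i=\langle r_i,w_{i-1}\rangle,\qquad p_i=\langle r_i,w_i\rangle .$$
Note that $|q_i|\le C$ for $m\le i\le n$.

**Lemma 3.** *For $m\le i<n$ we have $q_i\le p_i\le q_{i+1}$ and*
$$q_{i+1}-q_i\ \ge\ c\,(|w_i|^2+a_i|r_i|^2)\ \ge\ c\sqrt{a_i}\,|p_i|.\tag{3}$$
*For $m\le i\le n$,*
$$|q_i|\le |q_m|\exp\Big(-c\sum_{j=m}^{i-1}\sqrt{a_j}\Big)+|q_n|\exp\Big(-c\sum_{j=i}^{n-1}\sqrt{a_j}\Big).\tag{4}$$

*Proof.* Let $\tau,\tilde\tau$ be the lengths of the two $i$-th segments. Then
$$q_{i+1}-p_i=\langle\tau v_i-\tilde\tau u_i,\,v_i-u_i\rangle=\tfrac12(\tau+\tilde\tau)|w_i|^2 .$$
Also
$$p_i-q_i=\langle x_i-y_i,\,v_i-v_{i-1}\rangle+\langle y_i-x_i,\,u_i-u_{i-1}\rangle .$$
The first term is at least $ca_i|r_i|^2$, because the curvature is positive. The second is nonnegative by (2). This gives (3).

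If $q_i\ge0$, then (3) gives $q_{j+1}\ge(1+c\sqrt{a_j})q_j$ for all $j\ge i$. If $q_i\le0$, it gives $|q_j|\ge(1+c\sqrt{a_j})|q_{j+1}|$ for all $j<i$. Since $a_j\le2$, (4) follows. ∎

### 4.2. A closing lemma

Let $M$ be the space of outgoing unit vectors on $\partial\Omega$. Its boundary $\partial M$ consists of the grazing vectors. Let $T$ be the map to the next contact with a scatterer, grazing or not. It preserves the measure $\mu=\cos\varphi\,ds\,d\varphi$, which is finite on $M/\Lambda$. We identify $z\in M$ with its *flight*, the segment from $z$ to $Tz$.

The *clearance* $\rho(z)$ is the minimum of $\cos\varphi(z)$, $\cos\varphi(Tz)$, and the distance from the flight to the scatterers other than the two at its ends. We call these others *third scatterers*. On $M/\Lambda$,
$$\mu\{\rho<\delta\}\le C\delta .\tag{5}$$
This is clear for the cosines. A flight passing within $\delta<\tau_*$ of a third scatterer $O$ lies on a line that meets the $\delta$-neighbourhood of $O$ and misses $O$. These oriented lines have measure $4\pi\delta$, which proves (5).

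The three quantities defining $\rho$ are Lipschitz in the endpoints. Hence there is a small $c_0>0$ with the following property:

**(S)** *If the endpoints of a flight $z$ slide along the boundary by at most $c_0\rho(z)$, the segment remains a flight and has clearance at least $\rho(z)/2$.*

Let $\tilde M$ be the set of oriented regular lines with a marked wall crossing, topologized by the velocity at that crossing. Then $T$, $\rho$ and $\mu$ lift to $\tilde M$, and $\tilde M/G$ has finite measure. Put
$$P_k=\{z\in\tilde M:\ \rho(T^nz)\ge k^{-1}(1+|n|)^{-3/2}\text{ for all }n\in\mathbb Z\}.$$
By (5) and Borel–Cantelli, almost every $z$ lies in some $P_k$. The next lemma is a closing lemma in the style of Katok [Ka].

**Lemma 4.** *Let $z_*\in\tilde M$, $k\ge1$ and $0<\varepsilon\le c_0$. There are a bounded neighbourhood $U$ of $z_*$ and an integer $n_0$ with the following property. Put $P=U\cap P_k$, and suppose that*
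$$z_j\in P,\qquad N_j\ge n_0,\qquad \gamma_j\in G,\qquad \gamma_j^{-1}T^{N_j}z_j\in P\qquad(1\le j\le s).\tag{6}$$
*Then $\gamma=\gamma_1\cdots\gamma_s$ translates a regular line forwards, so it is a billiard class. One period of this line is obtained from the flights $\gamma_1\cdots\gamma_{j-1}T^iz_j$, $0\le i<N_j$, by sliding the endpoints of each flight along the walls by at most $\varepsilon$ times its clearance.*

*Proof.* We fix $n_0$ below. Choose $U$ so small that its points cross one short wall arc in the same direction, and have the same itinerary at times $|i|\le n_0$.

The folding map $X\to Q$ lifts to a map $X\to\Omega$, under which $G$ acts by lattice translations. Fold the listed flights and their $\gamma$-translates into $\Omega$. This gives a sequence of scatterers that is periodic up to translation. Let $(y_i)$ be a periodic chain for it.

Consider the $j$-th block, indexed from $0$, and let $(x_i)$ be the true trajectory containing it. The scatterers of $x$ and $y$ agree for $-n_0\le i\le N_j+n_0$. Both $z_j$ and $T^{N_j}z_j$ lie in $P_k$, so
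$$\sqrt{a_l}\ge k^{-1/2}\max\{(1+|l|)^{-3/4},\,(1+|N_j-l|)^{-3/4}\}.$$
Let $-1\le i\le N_j$ and $h=\min(|i|,|N_j-i|)$. Lemma 3 gives
$$|w_i|^2+a_i|r_i|^2\le C\exp\big(-ck^{-1/2}(n_0+h)^{1/4}\big).$$
On the other hand, $a_i$ and the clearances of the two flights at $x_i$ are at least $k^{-1}(2+h)^{-3/2}$.

Take $n_0$ large in terms of $k$ and $\varepsilon$. Then for $0\le i\le N_j$ we have $|w_{i-1}|+|w_i|<a_i$, so $y$ reflects transversally at $y_i\in\partial O_i$. Moreover the boundary arc from $x_i$ to $y_i$ is shorter than $\varepsilon$ times either adjacent clearance. By (S), $y$ is a regular periodic orbit.

Lift the slides to $X$. At a junction of two blocks, the two slid endpoints lie on one short wall arc and fold to the same point, so they coincide. The lifted flights therefore form a regular line translated by $\gamma$. ∎

For each $\varepsilon$, countably many such sets $P$ cover almost all of $\tilde M$. Poincaré recurrence and the case $s=1$ show that regular periodic orbits are dense in $M$ (compare [BSC]).

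**Proposition 5.** *Under the hypothesis of Theorem A, $\lambda=\lambda'$.*

*Proof.* Fix $P$ as in Lemma 4. Let $H$ be the semigroup generated by all elements $\gamma_j$ that occur in (6). It consists of billiard classes whose axes meet a fixed bounded set. By Lemma 2, $\lambda=\lambda'$ on $E_H$.

Let $z^\pm$ be the endpoints of the line of $z$. For almost every $z\in P$ there are arbitrarily large $N$ and elements $\gamma_N$ with $\gamma_N^{-1}T^Nz\in P$. Then $\gamma_N\in H$ and $\gamma_No\to z^+$. Since the axes pass near $o$, also $\gamma_N^+\to z^+$. Backward recurrence gives $\eta_N$ with $\eta_NT^{-N}z\in P$. Then $\eta_N\in H$ and $\eta_N^-\to z^-$. Hence $(z^-,z^+)\in E_H$.

So countably many sets $E_H$ cover $\lambda$-almost all of $\partial^2X$. It follows that $\nu=\lambda'-\lambda$ is a nonnegative measure. By Lemma 2, almost every regular line is also a limit of axes of billiard classes.

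For a billiard class $\gamma$, let $L_\gamma\subset\partial^2X$ be the set of pairs linked with $(\gamma^-,\gamma^+)$. Apply (G4) to an axis of $\gamma$ in each space. A fundamental domain for $\langle\gamma\rangle$ in $L_\gamma$ has $\lambda$-measure $4\ell(\gamma)$ and $\lambda'$-measure $4\ell'(\gamma)$. Thus $\nu(L_\gamma)=0$.

Every complete geodesic of $X$ is crossed by a positive measure of regular lines, and linking is an open condition. So the countably many sets $L_\gamma$ cover $\partial^2X$, and $\nu=0$. ∎

## 5. Proof of Theorem A

Orient $X$ and $X'$ compatibly with the identification of their boundaries. Let $\mathcal G\subset\partial^2X$ be the set of pairs joined by a regular line in both spaces. It has full measure for $\lambda=\lambda'$. Write $g\mapsto g'$ for the resulting correspondence of lines.

**Lemma 6.** *If $g,k\in\mathcal G$ cross at angle $\theta$, then so do $g',k'$.*

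*Proof.* We follow Otal [Ot]. Parametrize positively crossing pairs $(g,k)$ by the unit tangent vector $v$ of $g$ at the crossing and the angle $\theta\in(0,\pi)$. By (G4), $\lambda\times\lambda=\sin\theta\,dv\,d\theta$, where $dv$ is Liouville measure. Let $\theta'(v,\theta)$ be the angle from $g'$ to $k'$.

Integrate over crossing pairs modulo $G$ in both spaces. For every continuous $F$ on $[0,\pi]$,
$$\int_{T^1S}\int_0^\pi F(\theta')\sin\theta\,d\theta\,dv=\operatorname{vol}(T^1S')\int_0^\pi F(\theta)\sin\theta\,d\theta .\tag{7}$$
Taking $F=1$ shows that the two volumes agree. Let $\Theta(\theta)$ be the mean of $\theta'(v,\theta)$ over $v$. For convex $F$, Jensen's inequality gives
$$\int_0^\pi F(\Theta(\theta))\sin\theta\,d\theta\le\int_0^\pi F(\theta)\sin\theta\,d\theta.\tag{8}$$

Take three concurrent lines of $\mathcal G$ with successive angles $\alpha,\beta$, where $\alpha+\beta<\pi$. Denote the image angles by $\alpha'$, $\beta'$ and $(\alpha+\beta)'$. The image lines are either concurrent or bound a triangle with angles $\alpha'$, $\beta'$ and $\pi-(\alpha+\beta)'$. In both cases $\alpha'+\beta'\le(\alpha+\beta)'$, since $X'$ is CAT(0). The measure $dv$ is rotation invariant, so averaging shows that $\Theta$ is superadditive. In particular it is nondecreasing.

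Suppose $\Theta(b)<b$ for some $b$. Then $\Theta(x)\le\Theta(b)/\lfloor b/x\rfloor<x$ on some interval $(0,a)$. This contradicts (8) for $F(x)=\max(a-x,0)$. Hence $\Theta(\theta)\ge\theta$ for all $\theta$, and (8) with $F(x)=x$ gives equality almost everywhere.

Now (7) with $F(x)=x^2$ gives $\iint(\theta'-\theta)^2\sin\theta\,d\theta\,dv=0$. So the lemma holds for almost all pairs, and by continuity for all pairs. ∎

**Lemma 7.** *For each $g\in\mathcal G$ there is an isometry $f_g:g\to g'$ such that $f_g(g\cap k)=g'\cap k'$ for every $k\in\mathcal G$ crossing $g$.*

*Proof.* Use the coordinates $(t,\theta)$ of (G4) along $g$ and $g'$. By Lemma 6, the map $k\mapsto k'$ has the form $(t,\theta)\mapsto(t',\theta)$. It preserves $\sin\theta\,dt\,d\theta$.

Two lines crossing $g$ at different points with the same angle are disjoint. Otherwise they would form with $g$ a triangle of angle sum greater than $\pi$. The order in which disjoint lines cross $g$ is determined by their endpoints. So $t'$ is strictly increasing in $t$.

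For almost every $\theta$, the map $t\mapsto t'$ is thus increasing and preserves Lebesgue measure. Hence $t'=t+h(\theta)$ for almost every $t$.

Suppose $h(\theta_1)\ne h(\theta_2)$ for two such angles. For almost every $t$, the images of $g$, $(t,\theta_1)$ and $(t,\theta_2)$ bound a nondegenerate triangle. Its angle sum is $\pi$ by Lemma 6, so it is flat [BH, II.2.9]. Its side on $g'$ has endpoints $t+h(\theta_1)$ and $t+h(\theta_2)$. Now move $t$ until this side crosses a wall at an interior point. This contradicts (G2).

So $t'-t$ is almost everywhere constant. By continuity it is constant on all lines of $\mathcal G$ crossing $g$. ∎

Let $Y\subset X$ and $Y'\subset X'$ be the unions of the lines of $\mathcal G$. They are dense. By Lemma 7 the maps $f_g$ agree at intersections. They define a $G$-equivariant bijection $f:Y\to Y'$, whose inverse is given by the symmetric construction.

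For $x,y\in Y$, the distance $d(x,y)$ is the infimum of the lengths of finite paths along lines of $\mathcal G$. To see this, approximate $[x,y]$ in length by a broken geodesic that meets walls only transversally and whose consecutive segments are transversal. Take its first and last segments on lines of $\mathcal G$. Since $\mathcal G$ has full measure, each remaining segment can be perturbed onto a line of $\mathcal G$. Consecutive lines still cross near the old vertices.

It follows that $f$ and $f^{-1}$ are 1-Lipschitz. So $f$ extends to an equivariant isometry $X\to X'$, and $\ell=\ell'$ on $G$. By (G2) it maps walls to walls, so it induces an intrinsic isometry $Q\to Q'$.

The interior of $Q$ is flat and connected, so the derivative of this isometry is a constant orthogonal matrix $R$. Its lift $\Omega\to\mathbb R^2/\Lambda'$ has the form $x\mapsto Rx+b$. Periodicity gives $R\Lambda\subset\Lambda'$, and the inverse map gives equality. Thus it extends to an isometry of the tori. This proves Theorem A. ∎

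## 6. Proof of Theorem B

We construct a topological conjugacy of the collision maps and extract from it an isomorphism $\psi$ as in Theorem A. We identify the two sets of scatterers.

### 6.1. Codes

A *code* of a trajectory is a bi-infinite sequence of scatterers listing, in order, all its transversal collisions and some of its grazing ones.

There are $\bar n$ and $\bar a>0$ such that any $\bar n$ consecutive listed collisions include one with $a_i\ge\bar a$. Otherwise a limit of trajectories would be a line missing the interior of every scatterer. So when $x$ is a coded trajectory, (4) becomes
$$|q_i|\le C\big(|q_m|e^{-c(i-m)}+|q_n|e^{-c(n-i)}\big).\tag{9}$$
Letting $m\to-\infty$ and $n\to\infty$ and using (3), we see that a code determines its trajectory.

Let $\Sigma$ be the closure, in the product topology, of the set of itineraries of regular periodic orbits, with all choices of the index $0$. It is the same for both tables. Its elements with a given zeroth symbol form a compact set.

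Passing to limits of collision points shows that each $\omega\in\Sigma$ is a code in each table. The states at index $0$ define maps
$$\pi:\Sigma\to M,\qquad \pi':\Sigma\to M'.$$
They are continuous by compactness and uniqueness. They are onto because regular periodic orbits are dense.

**Lemma 8.** *(a) Only countably many trajectories have more than one grazing collision. (b) Every fibre of $\pi$ is countable.*

*Proof.* (a) The piece of trajectory between two successive grazing collisions lifts to a geodesic segment of $X$ tangent to a wall at each end. Prolong it along these two walls to a complete geodesic. By uniqueness of geodesic segments, this geodesic is determined by the two walls and one end of each. There are countably many such choices.

(b) The argument is a version of the linear complexity bound of [BSC]. Let $x$ be the trajectory of $z\in M$. We may assume it is not regular. Place a short perpendicular section at the midpoint of each of its flights.

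Given $\omega\in\pi^{-1}(z)$, take regular trajectories $x^n\to x$ whose itineraries tend to $\omega$. For large $n$, $x^n$ crosses the $j$-th section with small offset $s$ and slope $\sigma$, not both zero. After passing to a diagonal subsequence, the signs of $s$ and $\sigma$ are eventually constant for each $j$. Call flight $j$ *forward diverging* if $s\sigma\ge0$, and call the sign of $s+\sigma$ its *side*. Define *backward diverging* by time reversal. Every flight is of at least one type.

Suppose flight $j$ is forward diverging. We claim that flight $j+1$ is too, and that the side at $j$ determines both the side at $j+1$ and whether $\omega$ lists the contact between them. There are three cases.

- The contact is transversal. Then it is listed. Up to an overall sign, the derivative of the map between the sections is
$$\begin{pmatrix}1&t_2\\0&1\end{pmatrix}\begin{pmatrix}1&0\\2\kappa/\cos\varphi&1\end{pmatrix}\begin{pmatrix}1&t_1\\0&1\end{pmatrix},$$
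where $t_1,t_2>0$ and $\kappa>0$ is the curvature. All entries of the product are positive, which gives the claim.
- The contact is grazing and the scatterer is on the opposite side. Then $x^n$ misses it and continues straight.
- The contact is grazing and the scatterer is on the same side, say below $x$. Then $x^n$ hits it before the point of contact, where its boundary has positive slope. The reflected ray lies above the tangent line there, and that line passes above the point of contact. So at the next section both offset and slope are positive.

This proves the claim, and its time reversal also holds.

If all flights are forward diverging, there are at most two possible patterns of listed contacts after any given flight. So there are at most two such codes. The same holds if all flights are backward diverging. Otherwise some flight $j$ is backward diverging and flight $j+1$ is forward diverging. Then $\omega$ is determined by $j$, the two sides, and whether the contact between them is listed. ∎

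### 6.2. Lengths detect tangencies

**Lemma 9.** *There are $C_1,c_1,\delta_0>0$ with the following property. Let a regular periodic orbit have flights $z_0,\dots,z_{N-1}$ in one period. Suppose that $z_0$ passes within $\delta\le\delta_0$ of a third scatterer $O$, and that*
$$\rho(z_i)\ge C_1\delta e^{-c_1\min(i,N-i)}\qquad(0\le i<N),$$
*where $O$ is disregarded in computing $\rho(z_0)$. Then inserting $O$ periodically into the itinerary gives the itinerary of a regular periodic orbit. Its length is at most $2\delta$ larger, and its two flights at $O$ lie within $C\delta$ of the line of $z_0$.*

*Proof.* Let $x$ be the given orbit, with $z_i$ running from $x_i\in O_i$ to $x_{i+1}$. Add a vertex $x_*$ on $z_0$ within $\delta$ of $O$. Let $y$ be a periodic chain for the new sequence, with $y_*\in O$. Since $y$ is a minimizer, the length bound holds.

Let $u_\pm$ be the directions of $y$ on the two sides of $y_*$, and $w_\pm$ the corresponding differences of directions. The proof of Lemma 3 applies at every step except the one at the new vertex. There (2) gives
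$$p_*-q_*=\langle y_*-x_*,\,u_+-u_-\rangle\ge-\delta(|w_-|+|w_+|).\tag{10}$$

The sequence $\dots,q_i,p_i,q_{i+1},\dots$ is periodic. Its other increments are nonnegative, and their sum over a period is at least $c(|w_-|^2+|w_+|^2)$. Hence $|w_\pm|\le C\delta$, and the total variation over a period is at most $C\delta^2$. At an index with $a_i\ge\bar a$, (3) gives $|p_i|\le C\delta^2$. So all $|q_i|\le C\delta^2$.

Apply (9) between successive insertions, and then (3). For a suitable $c_1$, the following holds at every original vertex $1\le i\le N$. The quantity $\sqrt{a_i}\,|r_i|$ and the two adjacent differences of directions are at most
$$E_i=C\delta e^{-c_1\min(i,N-i)} .$$

For large $C_1$ we have $a_i\ge3E_i$. Thus $y$ reflects transversally at $y_i\in\partial O_i$, and $|r_i|^2\le E_i$. Since $r_i$ is a chord of $\partial O_i$, its component perpendicular to either flight at $x_i$ is at most
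$$a_i|r_i|+C|r_i|^2\le CE_i .$$
Also $y_*$ lies within $C\delta$ of the line of $z_0$, because $|w_\pm|\le C\delta$ and flights have bounded length.

For small $\delta_0$, the part of $y$ from $y_i$ to $y_{i+1}$ therefore lies within $CE_i$ of the flight $z_i$ prolonged by $\tau_*/2$ at each end. The prolongations stay at distance at least $\tau_*/2$ from third scatterers. So for large $C_1$ this part meets no third scatterer, except $O$ when $i=0$. By convexity it meets $O_i$ and $O_{i+1}$ only at its ends. For $i=0$ this uses that, for large $C_1$, both $u_\pm$ point out of $O_0$ at $y_0$ and into $O_1$ at $y_1$.

Finally, $u_+\ne u_-$. Otherwise the increment (10) is zero, so all increments vanish. Then $y$ is the same path as $x$, and $y_*$ lies on $z_0$, which misses $O$. So $y$ reflects transversally at $O$ as well. ∎

Let $B\subset\partial M$ be the set of grazing vectors whose trajectories have no other grazing collision. Its complement in $\partial M$ is countable by Lemma 8(a). For $z\in B$, the fibre $\pi^{-1}(z)$ is a single code $\omega(z)$. By compactness, $\omega(z)$ is continuous in $z$.

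**Lemma 10.** *For every $z\in B$, the vector $\pi'(\omega(z))$ is grazing.*

*Proof.* By continuity it suffices to find one such $z$ in each arc of $\partial M$. Choose a compact set $K\subset B$ of positive length in the arc, and let $O$ be its scatterer.

Move each vector of $K$ away from $O$ along the normal by all distances in $(0,\delta)$. For small $\delta$, the flights through the resulting vectors form a set $Z_\delta$ of measure $b\delta$. Here $b>0$ is the measure of the set of directions of $K$. Consider the conditions
$$\rho(T^i\zeta)\ge4C_1\delta e^{-c_1|i|}\qquad(i\in\mathbb Z)\tag{11}$$
on $\zeta\in Z_\delta$, with $O$ disregarded at $i=0$.

By (5), the points violating (11) at some $|i|>n_1$ have measure at most $C\delta e^{-c_1n_1}$. Fix $n_1$, independently of $\delta$, so that this is less than $b\delta/2$. For $|i|\le n_1$, the clearances in (11) are bounded below on $Z_\delta$ uniformly in small $\delta$, because $K$ is a compact subset of $B$. So for small $\delta$, (11) holds on a subset $Z\subset Z_\delta$ of positive measure.

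Choose a set $P$ from Lemma 4 that meets the lift of $Z$ in positive measure. By recurrence there is a long orbit segment that starts and ends in this intersection, modulo $G$. Close it by Lemma 4. By (S), and by (11) at both ends of the segment, the resulting periodic orbit satisfies the hypothesis of Lemma 9 with $2\delta$ in place of $\delta$.

We obtain two regular periodic itineraries $\alpha_\delta$ and $\beta_\delta$ whose lengths differ by at most $4\delta$. Here $\beta_\delta$ is $\alpha_\delta$ with $O$ inserted, and we place this symbol at index $0$.

By hypothesis both itineraries occur in $Q'$, with the same lengths. Let $\varphi'_\delta$ be the collision angle of $\pi'(\beta_\delta)$. Deleting this vertex from the $Q'$-orbit shortens a period by at least $c\cos^2\varphi'_\delta$. The shortened path is a competitor in the minimization problem solved by the $Q'$-orbit of $\alpha_\delta$. Therefore
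$$c\cos^2\varphi'_\delta\le4\delta .$$

As $\delta\to0$, a subsequence of $\pi(\beta_\delta)$ converges to some $z\in K$, by the last assertion of Lemma 9. Then $\beta_\delta\to\omega(z)$ along this subsequence, and $\pi'(\omega(z))$ is grazing. ∎

### 6.3. Continuation across tangencies

**Proposition 11.** *There is a homeomorphism $\Phi:M\to M'$, equivariant with respect to $A$, such that $\Phi\pi=\pi'$, $\Phi(\partial M)=\partial M'$ and $\Phi T=T'\Phi$.*

*Proof.* Let $M_1\subset M$ be the set of points whose trajectories have at most one grazing collision. Its complement is countable. Over $z\in M_1$ there are at most two codes, and they differ by the grazing symbol. By Lemma 10 they code the same trajectory of $Q'$. Hence $\Phi=\pi'\pi^{-1}$ is single-valued on $M_1$. By compactness it is continuous there.

For arbitrary $z\in M$, let $D_n$ be nested disc or half-disc neighbourhoods shrinking to $z$. Every element of $\Sigma$ is a limit of regular itineraries, so
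$$\pi'(\pi^{-1}z)=\bigcap_n\overline{\Phi(D_n\cap M_1)} .$$
Each $D_n\cap M_1$ is connected, since only countably many points have been removed. So the right side is a nested intersection of compact connected sets, and is connected. The left side is countable by Lemma 8(b). It is therefore a single point.

Thus $\Phi$ is defined and continuous on all of $M$. By symmetry it is a homeomorphism, and so it preserves boundaries. Equivariance is clear.

Every flight is a limit of flights between the same two scatterers that are transversal at both ends: join interior points of the scatterers near its endpoints. So it is a limit of flights of regular periodic orbits. Hence some $\omega\in\Sigma$ lists $z$ and $Tz$ consecutively. It follows that $\Phi(Tz)=T'^{\,r}\Phi(z)$ for some $r\ge1$, with all intermediate contacts grazing.

Apply the same fact to $\Phi^{-1}$ along these $r$ flights. We get $Tz=T^sz$ with $s\ge r$, again with all intermediate contacts grazing. These contacts are distinct points on a straight line in the plane. So $s=r=1$. ∎

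### 6.4. Recovering the marking

Let $(x,v)\in\Omega\times S^1$. We define a compact convex set $K(x,v)\subset\Omega'$ and a unit vector $V(x,v)$.

- If $x\notin\partial\Omega$, then $(x,v)$ lies on a unique flight $z$. Let $K(x,v)$ be the closed flight $\Phi(z)$, and $V(x,v)$ its direction.
- If $x\in\partial\Omega$, then $v$ is the incoming or outgoing velocity at a contact $z$. Let $K(x,v)$ consist of the foot point of $\Phi(z)$, and let $V(x,v)$ be the corresponding velocity there. This is consistent at grazing contacts.

Suppose $(x_n,v_n)\to(x,v)$ with $x_n\notin\partial\Omega$. Along a subsequence, the flights through these points converge to a straight piece of trajectory through $(x,v)$, from a contact $z$ to a contact $T^rz$. By Proposition 11, their images converge to the straight piece from $\Phi z$ to $T'^{\,r}\Phi z$. This piece contains $K(x,v)$ and has direction $V(x,v)$. For sequences with $x_n\in\partial\Omega$, use the continuity of $\Phi$ directly. We conclude that $V$ is continuous and $K$ is lower semicontinuous.

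Michael's theorem [Mi] states that a lower semicontinuous map from a paracompact space to the nonempty closed convex subsets of a Banach space has a continuous selection. Extend $A$ linearly to $\mathbb R^2$, and apply the theorem to the $\Lambda$-periodic map $K(x,v)-Ax$. We obtain a continuous equivariant choice $f(x,v)\in K(x,v)$.

The map $(f,V):Q\times S^1\to Q'\times S^1$ commutes with reflection at the boundary. The bundle $T^1S$ consists of two copies of $Q\times S^1$ glued by this reflection. So $(f,V)$ doubles to a continuous map
$$\Psi:T^1S\to T^1S' .$$

Construct $\Psi'$ in the same way from $\Phi^{-1}$. The composition $\Psi'\Psi$ moves each vector along its own closed flight and fixes the vectors over the boundary. The straight-line homotopy joins it to the identity. The same holds for $\Psi\Psi'$. Hence $\Psi$ is a homotopy equivalence.

Since $G$ is the quotient of $\pi_1(T^1S)$ by its centre, $\Psi$ induces an isomorphism $\psi:G\to G'$. The map $\Psi$ sends the lift of a regular periodic orbit, flight by flight, to a loop homotopic to the lift of the orbit with the same itinerary. These two orbits have equal lengths. So $\ell'(\psi\gamma)=\ell(\gamma)$ for every billiard class $\gamma$, and Theorem A completes the proof. ∎
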